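\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\thk}{th}

\title[MCF from singular minimal hypersurfaces]{Mean curvature flow from minimal hypersurfaces with arbitrary singularities}
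\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that mean curvature flow detects the singularities of a minimal hypersurface, up to codimension seven, with no assumption on their structure.

Let $M$ be the connected support of a stationary integral $n$-varifold in a closed $(n+1)$-manifold. Then either the singular set of $M$ has dimension at most $n-7$, or the level set flow of $M$ instantly contains a neighbourhood of $M$. The bound $n-7$ is sharp. In particular, for $2\le n\le 6$ the flow fattens if and only if $M$ is singular.
\end{abstract}

\maketitle

\section{Introduction}

Hypersurfaces move by mean curvature flow when their normal velocity is the mean curvature vector. If the initial hypersurface $M$ is singular, its evolution need not be unique. This is recorded by the level set flow $F_t(M)$, the largest family of closed sets that starts from $M$ and avoids smooth flows. One says that the flow \emph{fattens} if it acquires an interior.

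Which singularities cause fattening? For $2\le n\le 6$, Chodosh, Daniels-Holgate and Schulze \cite{CDHS} treated an isolated singularity modelled on a smooth cone, using barriers built from the self-expanders of the cone. A general singularity has no such model. The singular set may be large, and the tangent cones may be singular, may fail to be unique, or may be planes of higher multiplicity, which do not fatten.

Here we allow all of these phenomena, for initial data that are minimal. Throughout, $(N^{n+1},g)$ is a closed connected Riemannian manifold with $n\ge2$, and $V$ is a nonzero stationary integral $n$-varifold in $N$ with support $M$. We write $\sing M$ for the set of points near which $M$ is not a smooth embedded hypersurface.

\begin{theorem}[Fattening dichotomy]\label{thm:dichotomy}
Let $2\le n\le 6$. If $\sing M=\emptyset$, then $F_t(M)=M$ for all $t$. Otherwise every singular point of $M$ lies in the interior of $F_t(M)$ for every $t>0$.
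\end{theorem}

This is a consequence of the next result, which holds in all dimensions. Here $\dim$ is Hausdorff dimension, and a set of negative dimension is empty.

\begin{theorem}[Structure theorem]\label{thm:main}
Suppose that $M$ is connected. Then at least one of the following holds.
\begin{enumerate}
\item[(i)] $\dim\sing M\le n-7$.
\item[(ii)] There is $C<\infty$ such that, for $0<t\le1$,
\[
F_t(M)\supset\{x\in N:\dist(x,M)<\exp(-Ct^{-4})\}.
\]
\end{enumerate}
\end{theorem}

Thus a stationary integral varifold that does not fatten satisfies the same bound on its singular set as an area-minimizing hypersurface. For each $n\ge 7$ there is an example with $F_t(M)=M$ and $\dim\sing M=n-7$; see Section \ref{sec:sharp}.

We record two consequences. The first concerns Brakke flows.

\begin{corollary}[Dynamical instability]\label{cor:brakke}
Suppose that $V$ is the reduced boundary of a set of finite perimeter, that $M$ is connected, and that \textup{(i)} fails. Then there is an integral Brakke flow $(\mu_t)_{t>0}$ with $\mu_t\rightharpoonup\|V\|$ as $t\searrow0$ and $\spt\mu_t\cap M=\emptyset$ for all $t>0$.
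\end{corollary}

The second makes no mention of the flow.

\begin{corollary}[Regularity of limit leaves]\label{cor:leaves}
Suppose that $M$ is connected, and that there are stationary $n$-varifolds whose supports $M_i$ are disjoint from $M$ and satisfy $\dist(M_i,M)\to0$. Then $\dim\sing M\le n-7$.
\end{corollary}

\begin{remark}
For $n\ge7$ we do not decide which hypersurfaces satisfying (i) fatten. We also do not treat non-minimal initial data, so our results do not contain those of \cite{CDHS}.
\end{remark}

\subsection{Related work}
Evans and Spruck \cite{ES} observed that two crossing lines fatten. For minimal cones, the link between fattening and the failure to minimize area is due to Ilmanen and White \cite{Trieste,IW15}; see also Ding \cite{Ding}. Isolated conical singularities are the subject of \cite{CDHS} and of recent work of J.~Chen \cite{Chen}. They underlie the examples of fattening from smooth initial data in \cite{IW24,Ketover,LZ}.

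The closest results to ours concern flat singular points. Stuvard and Tonegawa \cite{ST} constructed a non-constant multi-phase Brakke flow from a stationary varifold that has a tangent plane of higher multiplicity, assuming a rate of convergence to the plane. They proposed stability under the flow as a way of ruling out singularities. Motegi \cite{Motegi} has since proved a further non-uniqueness theorem in this direction. Theorem \ref{thm:main} and Corollary \ref{cor:brakke} carry out the proposal for level set flows and for boundaries in closed manifolds, for every type of singularity.

For a general stationary integral varifold one cannot do better than $\dim\sing M\le n-1$, a bound announced in \cite{OAI}. The bound $n-7$ is known for stable hypersurfaces without classical singularities, by Schoen--Simon \cite{SS} and Wickramasekera \cite{Wic}. We do not know that $V$ is stable, even in small balls, and we apply \cite{Wic} only to certain blow-up limits.

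\subsection{Strategy of proof}
Flow the $\eps$-neighbourhood of $M$ for time $|\log\eps|^{-1/4}$. These times are summable along $\eps=\exp(-2^j)$. So if the flow always covers the $\sqrt\eps$-neighbourhood, then (ii) holds. Otherwise there are arbitrarily small \emph{slow} scales $\eps$, at which the flow stays close to some point of $M$. The proof that (i) then holds has four steps.
\begin{enumerate}
\item The distance to the flow satisfies a Harnack inequality with a polynomial loss on any connected stationary varifold. Hence the flow stays within $\rho=\eps^\theta$ of \emph{every} point of $M$.
\item We approximate the flow by a smooth monotone flow in $N\times\RR$. It carries a positive Jacobi field with values in $[\eps^5,1]$, so its blow-ups are stable over a long range of scales. Thus it is flat at some scale, away from a set of codimension seven.
\item Flatness does not exclude sheets of $M$ that cross at a tiny angle and are joined by necks smaller than $\rho$. We prove a pointwise estimate, which says that every steep point of the flow moves quickly. It follows that $M$ lies within $C\rho$ of disjoint smooth sheets.
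\item The total thickness of these sheets is almost superharmonic. So sheets that meet at one point stay together in a ball independent of $\eps$, and Allard's theorem applies.
\end{enumerate}

Several ingredients come from earlier work. Ilmanen \cite{Ilm96} used the distance between singular minimal hypersurfaces as a supersolution, and Bamler--Kleiner \cite{BK} used the separation of sheets of a flow in a similar way. Approximation by graphs is from \cite{ES} (see also \cite{SaS}), and the logarithmic derivation of stability is from \cite{FCS}. The tilt function and its truncation appear in \cite{SS} and in Bellettini's work \cite{Bel}. Our area comparisons are versions of White's one-sided minimization \cite{Wh00}.

\subsection{Organization}
Section \ref{sec:prelim} lists the results we use. The four steps occupy Sections \ref{sec:slow}--\ref{sec:reg}. Section \ref{sec:proofs} contains the proofs of the main results and the example. Two lemmas are proved in Appendix \ref{app}.

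\section{Preliminaries}\label{sec:prelim}

We write $D$ for the ambient connection, $\nabla$ for tangential gradients, and $\tr_S$ for the trace over a hyperplane $S$. Fix $\Lambda\ge0$ with $\Ric\ge-\Lambda$.

\subsection{The level set flow}
We refer to \cite{Ilm92,Ilm94,HW} for the following facts. Level set flows and supports of Brakke flows are weak set flows, and the support of a stationary $n$-varifold is a static weak set flow. Initially disjoint weak set flows stay disjoint. Let $Z_t$ be a weak set flow, let $t_0>0$ and $y\in Z_{t_0}$, and let $\psi$ be smooth near $(y,t_0)$. If $\psi\le0$ on $Z_t$ for $t\le t_0$, while $\psi=0$ and $D\psi\neq0$ at $(y,t_0)$, then
\begin{equation}\label{eq:barrier}
\partial_t\psi\ge\tr_{(D\psi)^\perp}D^2\psi\quad\text{at }(y,t_0).
\end{equation}

Let $w$ be the viscosity solution of the level set equation with $w(\cdot,0)=\dist(\cdot,M)$, and put $Z^a_t=\{w(\cdot,t)\ge a\}$. Then $F_t(M)=\{w(\cdot,t)=0\}$ and $Z_t^a=F_t(Z^a_0)$. The function $w(\cdot,t)$ is $e^{\Lambda t}$-Lipschitz and vanishes on $M$, so $w(\cdot,t)\le e^{\Lambda t}w(\cdot,0)$. By comparison,
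\begin{equation}\label{eq:mono}
w(x,t+t')\le e^{\Lambda t}w(x,t').
\end{equation}
In particular $F_t(M)$ increases with $t$.

Let $\cQ f=\sqrt{1+|Df|^2}\,\Div\big(Df/\sqrt{1+|Df|^2}\big)$. The next lemma is proved in Appendix \ref{app}. Its inequalities hold in the viscosity sense, that is, for smooth functions that touch $f$ from below in $\{t\le t_0\}$ at a point $(x,t_0)$ with $t_0>0$.

\begin{lemma}\label{lem:dist}
There are $d_0\in(0,1)$ and $C$, depending only on $N$, such that the distance $d(x,t)=\dist(x,Z_t)$ to any weak set flow has the following properties.
\begin{enumerate}
\item[(a)] Where $0<d<d_0$, the function $f=d^{1/n}$ satisfies $\tr_SD^2f\le(\partial_tf)_++Cf$ for every hyperplane $S$.
\item[(b)] If $\Psi$ is smooth and nondecreasing with $\spt\Psi'\subset(0,d_0)$, then $f=\Psi(d)$ satisfies
\[
|Df|=\Psi'(d),\qquad \partial_tf\ge\cQ f-Cd\,\Psi'(d)-\frac{\Psi''(d)}{1+\Psi'(d)^2}.
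\]
\end{enumerate}
\end{lemma}

\subsection{Stationary varifolds}
Put $\mu=\|V\|$ and $\Delta_Vf=\tr_{T_xV}D^2f$. Let $\Theta(x,r)=\mu(B_r(x))/(\omega_nr^n)$ and let $\Theta(x)$ be the density. We use the monotonicity formula, the constancy theorem, and Allard's compactness and regularity theorems \cite{All,Sim}. Thus $C^{-1}\le\Theta(x,r)\le C$ for $x\in M$ and $r\le1$, and $M$ has finitely many components. We also use the Sobolev inequality
\begin{equation}\label{eq:sob}
\|f\|_{L^{n/(n-1)}(\mu)}\le C\int(|\nabla f|+|f|)\,d\mu.
\end{equation}

A ball $B_r(x)$ is \emph{$(k,\eta)$-symmetric} if, after rescaling it to unit size, $V$ is $\eta$-close to a cone that is invariant under a $k$-dimensional space of translations. By monotonicity, if $R$ is small and $R/r$ is large in terms of $\eta$, then every $x\in M$ is the centre of a $(0,\eta)$-symmetric ball with radius in $[r,R]$. Applying the Minkowski estimate for quantitative strata \cite{NV} in balls of radius $R$ gives the following.

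\begin{theorem}[\cite{NV}]\label{thm:NV}
Let $k\ge0$ and $0<r<R\le1$. The points of $M$ that are not the centre of any $(k+1,\eta)$-symmetric ball with radius in $[r,R]$ can be covered by $C(\eta,V)R^{-n}(R/r)^k$ balls of radius $r$.
\end{theorem}

Let $\mathcal S$ be the class of stationary integral $m$-varifolds in a ball of $\RR^{m+1}$ with two properties. First, $\int|A|^2\zeta^2\le\int|\nabla\zeta|^2$ for all $\zeta$ compactly supported in the regular part. Second, no tangent cone is supported on three or more distinct half-hyperplanes with a common boundary. By the Hopf boundary point lemma, the second property implies the structural hypothesis of \cite{Wic}.

\begin{theorem}[\cite{Wic}]\label{thm:wic}
Every $W\in\mathcal S$ has $\dim\sing W\le m-7$. A sequence in $\mathcal S$ with bounded mass has a subsequence that converges as varifolds, and smoothly, with multiplicity, away from the singular set of the limit.
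\end{theorem}

\subsection{Smooth flows}\label{sec:smooth}
Let $\Gamma_t$ be smooth properly embedded hypersurfaces with unit normal $\nu$ and mean curvature vector $H\nu$, moving with normal speed $v=H+\ff$, where $\ff$ is constant. Write $\square=\partial_t-\Delta_{\Gamma_t}$. Suppose that $\ff$ is small and that the metric on $B_1(X)$ is close to Euclidean. The localized monotonicity formula \cite{Ecker} then gives the mean value inequality
\begin{equation}\label{eq:mv}
\Phi(X,0)\le C\int_{-1}^0\int_{\Gamma_t\cap B_{1/2}(X)}\Phi\,dt
\qquad\text{if }X\in\Gamma_0,\ \Phi\ge0,\ \square\Phi\le0.
\end{equation}
The case $\Phi=1$ is a lower bound for area. We also use White's theorem \cite{Wh05} (see also \cite{Ecker}): if the localized Gaussian density ratios at a given scale are sufficiently close to one, then the curvature is bounded at that scale.

\section{Slow scales}\label{sec:slow}

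Until Section \ref{sec:proofs} we assume that $M$ is connected. Put
\[
L_j=2^j,\qquad \eps_j=e^{-L_j},\qquad \tau_j=L_j^{-1/4}.
\]
Call the index $j$ \emph{slow} if $\dist(M,Z^{\eps_j}_{\tau_j})<\eps_{j-1}$.

\begin{lemma}\label{lem:osgood}
If only finitely many indices are slow, then Theorem \ref{thm:main}\textup{(ii)} holds.
\end{lemma}

\begin{proof}
For large $j$ we have $Z^{\eps_j}_{\tau_j}\subset Z^{\eps_{j-1}}_0$. By the semigroup property, $Z^{\eps_j}_{\tau_j+\dots+\tau_{k+1}}\subset Z_0^{\eps_k}$ for large $k$ and all $j>k$. Let $j\to\infty$. We find that $w(x,t_k)=0$ whenever $\dist(x,M)<\eps_k$, where $t_k=\sum_{j>k}\tau_j=c\,2^{-k/4}$. Now use \eqref{eq:mono}.
\end{proof}

From here to the end of Section \ref{sec:reg} we assume that infinitely many indices are slow. We let $j$ be a large slow index and drop it from the notation. Constants do not depend on $j$, and $o(1)$ denotes a quantity that tends to zero uniformly as $j\to\infty$.

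\begin{prop}\label{prop:harnack}
There is $\theta\in(0,1)$ such that every $x\in M$ is within distance $\rho:=\eps^\theta$ of a point that lies in $Z_t^{\eps/2}$ for all $t\in[0,\theta\tau]$.
\end{prop}

\begin{proof}
Let $d(x,t)=\dist(x,Z^\eps_t)$ and $\lambda=L/\tau=L^{5/4}$, and set
\[
f_0(x)=\min\Big\{d_0^{1/n},\ \min_{0\le t\le\tau}\big(d(x,t)^{1/n}+e^{-\lambda t}\big)\Big\}.
\]
By \eqref{eq:mono}, $d\ge\eps/4$ near $M$, so $f_0$ is Lipschitz and semiconcave there. Where $f_0<d_0^{1/n}$, the inner minimum is attained at a positive time. Lemma \ref{lem:dist}(a) therefore gives $\tr_SD^2f_0\le(\lambda+C)f_0$ for all $S$, in the viscosity sense and hence almost everywhere near $M$.

We smooth $f_0$ by Riemannian convolution \cite{GW}. Near any point the result is an average of compositions of $f_0$ with maps that are $C^2$-close to the identity. Since $Df_0$ is bounded and $D^2f_0$ is bounded above, the inequality is preserved up to an arbitrarily small error. We obtain a smooth $f$ with $|f-f_0|\le f_0/10$ and $\Delta_Vf\le2\lambda f$ on $M$.

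Let $U=-\log f$, so that $\Delta_VU\ge|\nabla U|^2-2\lambda$. Multiplying by $\omega(U)$ and integrating gives
\begin{equation}\label{eq:cacc}
\int\omega(U)|\nabla U|^2\,d\mu\le4\lambda\int\omega(U)\,d\mu\qquad\text{if }\omega>0\text{ and }\omega'\ge-\tfrac12\omega.
\end{equation}
Let $a\ge L^{3/4}$ be a value of $U$ on $M$. Since $|f_0(x)-f_0(y)|\le\dist(x,y)^{1/n}$, the lower mass bound gives
\begin{equation}\label{eq:level}
\mu(\{|U-a|\le1\})\ge c\,e^{-n^2a}.
\end{equation}
For a constant $B\ge2$ to be chosen, put
\[
J(p)=\int\exp\big(-p(U-a)_+-pB(a-U)_+\big)\,d\mu,\qquad \gamma=\tfrac n{n-1}.
\]
By \eqref{eq:sob} and \eqref{eq:cacc}, $J(\gamma p)^{1/\gamma}\le C(1+Bp\sqrt\lambda)J(p)$ for $p\le\frac12$. We iterate this along $p_i=\gamma^i/a$ until $p_i\in(\frac12,1]$. For large $j$ we have $B\sqrt\lambda\le a$, so the $i$th constant is at most $C\gamma^i$. Using \eqref{eq:level} at the last step, we get
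\[
J(1/a)\ge c\,J(p_i)^{\gamma^{-i}}\ge c\,\big(c\,e^{-B-n^2a}\big)^{2/a}\ge c_0,
\]
where $c_0>0$ does not depend on $B$. Fix $B$ with $e^{-B/2}\mu(N)\le c_0/2$. Then
\[
\mu(\{a/2\le U\le Ba\})\ge c_0/2.
\]

Only boundedly many of these sets can be disjoint. Now $U(M)$ is an interval because $M$ is connected, and $\max_MU\ge L/(4n)$ because $j$ is slow. Hence $U\ge3\theta L$ on $M$ for some fixed $\theta\in(0,1)$. So for each $x\in M$ there is $t\le\tau$ with $d(x,t)^{1/n}+e^{-\lambda t}\le2e^{-3\theta L}$. Then $t\ge\theta\tau$ and $d(x,t)\le\rho$, and \eqref{eq:mono} completes the proof.
\end{proof}

\section{Approximating flows}\label{sec:approx}

\subsection{Construction}
Put $m=n+1$, $\hat N=N\times(-1,1)$ and $\hat M=M\times(-1,1)$. Let $z$ be the last coordinate, and write $\hat x=(x,0)$.

\begin{prop}\label{prop:flow}
There are increasing open sets $E_t\supset\hat M$ in $\hat N$, for $0<t\le\theta\tau$, whose boundaries $\Gamma_t$ are smooth and move outwards with speed $v=H+\ff>0$, where $\ff=C\eps$. They have the following properties.
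\begin{enumerate}
\item[(a)] Every point of $\hat M$ is within $\rho$ of a point outside $\overline{E_{\theta\tau}}$.
\item[(b)] The functions $v$ and $\phi=\langle\nu,\partial_z\rangle$ solve $\square f=(|A|^2+\Ric(\nu,\nu))f$, and $\eps^5\le\phi\le1$.
\item[(c)] For balls centred in $\{|z|\le\frac12\}$ with radius $r\in[\eps,c]$,
\[
\cH^m(\Gamma_t\cap B_r)\le Cr^m,\qquad \int_0^{\theta\tau}\!\!\int_{\Gamma_t\cap B_r}(v+rv^2)\,dt\le Cr^{m+1}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Fix a smooth nondecreasing function $\vartheta$ that equals $0$ on $(-\infty,\frac1{16}]$, equals $1$ on $[\frac18,\infty)$, and is concave where $\vartheta\ge\frac18$. Put $\Psi(a)=\eps^{-3}(2\vartheta(a/\eps)-1)$. Since $(\vartheta'')^2\le C\vartheta'$, we have
\[
\Psi'\le C\eps^{-4},\qquad |\Psi''|/(1+\Psi'^2)\le C_1\eps^{-3}.
\]
Let $\varsigma$ be smooth and nondecreasing with $\varsigma'\le C$, equal to $0$ below $\frac12\eps^{-3}$ and to $C_1\eps^{-3}$ above $\frac34\eps^{-3}$. On $N$ we solve
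\[
\partial_tu=\cQ u+\ff\sqrt{1+|Du|^2}+\varsigma(u),\qquad u(\cdot,0)=u_0:=-\Psi(\dist(\cdot,M)).
\]
The maximum principle gives $|Du|\le C\eps^{-4}$ for $t\le1$. So the equation is uniformly parabolic, and it has a solution that is smooth for $t>0$.

By Lemma \ref{lem:dist}(b) for the static flow $M$, the function $u_0$ is a subsolution if $\ff=C\eps$ with $C$ large. Hence $u\ge u_0$, and then $\partial_tu\ge0$ by comparison. The strong maximum principle gives $\partial_tu>0$. The same lemma shows that $\Psi(\dist(\cdot,Z_t^{\eps/2}))+C\eps^{-3}t$ is a supersolution, and it lies above $u_0$ at $t=0$. Thus, for $t\le\tau$,
\[
u\ge\eps^{-3}\ \text{on }M,\qquad u\le-\tfrac12\eps^{-3}\ \text{on }Z_t^{\eps/2}.
\]
Let $E_t=\{z<u(\cdot,t)\}\cap\hat N$. Then (a) follows from Proposition \ref{prop:harnack}. In $\hat N$ the term $\varsigma(u)$ vanishes, so the equation is invariant under translations in $t$ and $z$. Together with the gradient bound, this gives (b).

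For (c), note that the $\eps$-neighbourhood of $M$ has volume at most $C\eps r^n$ in any ball of radius $4r$. Also $\Delta\dist(\cdot,M)\le C/\dist(\cdot,M)$. By the divergence theorem, the level sets $\{\dist(\cdot,M)=a\}$ with $\frac\eps{16}\le a\le\frac\eps8$ have area at most $Cr^n$ in balls of radius $3r$, for almost every $a$. So the graph of $u_0$ has area at most $Cr^m$ in $B_{2r}$. On the region swept out by the flow, $\nu$ is a smooth unit vector field with $\Div\nu=-H\le\ff$. Apply the divergence theorem to $\zeta\nu$ on $\{u_0+\delta<z<u(\cdot,t)\}$, where $\zeta$ is a cutoff function, and let $\delta\to0$. This gives the area bound. Next, $\iint v$ is the volume swept out. Finally, the bound for $\iint v^2$ follows from
\begin{equation}\label{eq:mass}
\frac d{dt}\int_{\Gamma_t}\zeta=\int_{\Gamma_t}\big(-\zeta v^2+v(\ff\zeta+D_\nu\zeta)\big).\qedhere
\end{equation}
\end{proof}

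\subsection{Blow-ups}\label{sec:blowups}
Put $r_*=e^{-\sqrt L}$. This is smaller than any negative power of $L$ and larger than any positive power of $\eps$. Let $x\in M$ and $\rho^{1/2}\le r\le r_*$. By Proposition \ref{prop:flow}(c) there is a time interval $I$ of length $r^2L^2$ with
\begin{equation}\label{eq:quiet}
\int_I\int_{\Gamma_t\cap B_{4r}(\hat x)}(v+rv^2)\,dt\le Cr^{m+3}L^3\le r^{m+2}.
\end{equation}
Fix such an interval. Call a ball $B_s(X)$ \emph{admissible} if $X\in B_{2r}(\hat x)$ and $rL^{-3}\le s\le r$. When an admissible ball is rescaled to unit size, the length of $I$ becomes at least $L^2$, and $\int_I\int_{\Gamma_t\cap B_2}(v+v^2)=o(1)$.

\begin{lemma}\label{lem:limit}
Take any sequence of admissible balls with $j\to\infty$, rescaled to unit size. After passing to a subsequence, there is $W\in\mathcal S$ in $B_2$ such that the averages of $\Gamma_t$ over any subintervals of $I$, of lengths bounded below, converge to $W$ as varifolds. The limit of the sets $\hat M$ is contained in $\spt W$.
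\end{lemma}

\begin{proof}
By \eqref{eq:mass}, the measures $\cH^m\llcorner\Gamma_t$ subconverge to a single limit, uniformly for $t\in I$. Outside a set of times of measure $o(1)$ we have $\int H^2=o(1)$. Allard's compactness theorem gives a stationary integral $W$ and the asserted convergence. The last statement follows from Proposition \ref{prop:flow}(a) and the lower area bound.

We have $\square\log\phi\ge|A|^2+|\nabla\log\phi|^2-o(1)$ and $|\log\phi|\le5L$. So for $\zeta\in C^\infty_c(B_2)$,
\[
\frac d{dt}\int_{\Gamma_t}\zeta^2\log\phi\ge\int_{\Gamma_t}(|A|^2\zeta^2-|\nabla\zeta|^2)-o(1)-C(\zeta)L\int_{\Gamma_t\cap B_2}(v+v^2).
\]
Average over $I$, whose length is at least $L^2$. We find times at which $\int H^2=o(1)$ and $\int(|A|^2\zeta^2-|\nabla\zeta|^2)\le o(1)$. By lower semicontinuity \cite{Hut}, the regular part of $W$ is stable.

Taking $\zeta$ to be a cutoff function for a small ball, we see that every tangent cone of $W$ is a limit, in any fixed ball, of smooth embedded hypersurfaces with bounded $\int|A|^2$. By Lemma \ref{lem:junction}, $W\in\mathcal S$.
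\end{proof}

Call an admissible ball $B_s(X)$ \emph{$\eta$-flat} if there is a unit vector field $e$, of constant direction in normal coordinates at $X$, whose tangential part satisfies
\[
\int_{t-s^2}^t\int_{\Gamma_{t'}\cap B_s(X)}|e^\top|^2\,dt'\le\eta s^{m+2}\qquad\text{whenever }[t-s^2,t]\subset I.
\]
Let $k_0=\max\{n-6,0\}$.

\begin{lemma}\label{lem:flat}
For every small $\eta>0$ there is $\eta_1>0$ such that the following holds for large $j$. If $B_r(x)$ is $(k_0,\eta_1)$-symmetric, then there is $\bar s\in[rL^{-3},r]$ such that every ball of radius $\bar s$ centred in $B_{10L\bar s}(\hat x)$ is admissible and $\eta$-flat.
\end{lemma}

\begin{proof}
We first show that $B_{r'}(\hat x)$ is $\eta$-flat for some $r'\in[r/L,r]$. If not, take counterexamples with $\eta_1\to0$ and $j\to\infty$, and rescale by $1/r$. Then $V\times\RR$ converges in $B_1$ to a stationary cone $\mathbf C$ that is invariant under a subspace of dimension $k_0+1>m-7$. Its support lies in $\spt W$. By Theorem \ref{thm:wic}, some point of this subspace is a regular point of $W$. By the constancy theorem $\spt\mathbf C$ is smooth there, so it is a hyperplane $P$.

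The multiplicity of $W$ is constant on the connected set $P\setminus\sing W$. Subtracting this multiple of $P$ leaves a stationary integral varifold whose support meets $P$ only in $\sing W$. By Ilmanen's maximum principle \cite[Theorem A]{Ilm96}, stationary varifolds whose supports meet in an $\cH^{m-2}$-null set are disjoint. So $W$ is a multiple of $P$ near the origin. Then $B_{cr}(\hat x)$ is $\eta$-flat for some $c>0$ and all large $j$, a contradiction.

Next we claim that there is $\beta=\beta(\eta)\in(0,\frac18)$ with the following property for large $j$: if $B_s(X)$ is $\eta$-flat and $Y\in B_{s/4}(X)$, then $B_{\beta s}(Y)$ is $\eta$-flat, provided it is admissible. By Lemma \ref{lem:limit} it suffices to consider $W\in\mathcal S$ with bounded mass ratios and $\int_{B_1}|e^\top|^2\,dW\le\eta$. As $\eta\to0$, such varifolds converge to unions of parallel hyperplanes. So by Theorem \ref{thm:wic}, for small $\eta$ they are smooth in $B_{1/2}$ with $|A|\le1$. Two disjoint sheets that meet $B_\beta(Y)$ then make an angle of at most $C\sqrt\beta$. The normalized tilt integral over $\overline{B_\beta(Y)}$ is thus at most $C\beta$, and the claim follows.

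Iterate the claim, starting from $B_{r'}(\hat x)$, until the radius $\bar s$ first falls below $r'L^{-3/2}$.
\end{proof}

\section{Sheeting}\label{sec:sheet}

We choose constants in the following order. First $\kappa>0$ is small, depending only on $n$, and $K=3/\kappa$. Then $\eta$ is small in terms of $\kappa$, and $\eta_1$ is given by Lemma \ref{lem:flat}.

Let $x,r,I$ be as in Section \ref{sec:blowups}, and suppose that $B_r(x)$ is $(k_0,\eta_1)$-symmetric. In the next two lemmas we rescale so that $\bar s=1$. We write $e_X$ for the vector field associated with the flat ball $B_1(X)$, and we put $e=e_{\hat x}$.

\begin{lemma}\label{lem:tilt}
For $t$ in the second half of $I$, we have $|e^\top|\le4\kappa+Kv$ on $\Gamma_t\cap B_{1/2}(\hat x)$.
\end{lemma}

\begin{proof}
If $Y\in\Gamma_t\cap B_{1/2}(X)$, the lower area bound in $B_{1/2}(Y)$ shows that, for one choice of sign,
\begin{equation}\label{eq:compat}
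|e_X\pm e_Y|\le C\sqrt\eta+o(1)\le\kappa\quad\text{at }Y.
\end{equation}
Call a point $(X,t)$ of the flow \emph{steep} if $|e_X^\top|-Kv\ge3\kappa$ there. We claim that for every steep point $(X,t)$ there is a steep point $(Y,t')\in B_{1/2}(X)\times[t-1,t]$ with $\phi(Y,t')\le\frac12\phi(X,t)$. Since $\eps^5\le\phi\le1$, this cannot be repeated $8L$ times. So there are no steep points in the region under consideration, and the lemma follows from \eqref{eq:compat}.

Suppose that the claim fails at $(X,0)$. Normalize $\phi$ so that $\phi(X,0)=2$, and let $g=|e_X^\top|$. By \eqref{eq:compat}, in $B_{1/2}(X)\times[-1,0]$ we have
\begin{equation}\label{eq:philower}
\phi\ge1\quad\text{wherever}\quad g-Kv\ge4\kappa.
\end{equation}
Set $P=(g-Kv-2\kappa-\kappa t)_+$. Where $P>0$ we have $g\ge\kappa$ and $|H|\le K^{-1}+o(1)$.

In Euclidean space, $\square\langle\nu,e_X\rangle=|A|^2\langle\nu,e_X\rangle$ and $g^2=1-\langle\nu,e_X\rangle^2$ give
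\[
g\,\square g=(g^2-1)|A|^2+g^{-2}|A(e_X^\top,\cdot)|^2\le g^2|A|^2-(|A|^2-\lambda_1^2),
\]
where $\lambda_1$ is the principal curvature of largest absolute value. By Cauchy--Schwarz, $\lambda_1^2\le m(H^2+|A|^2-\lambda_1^2)$, so $|A|^2-\lambda_1^2\ge\frac1{m+1}|A|^2-H^2$. On $\{P>0\}$ the ambient metric adds an error $o(1)(1+|A|^2)$. With $b=\frac1{2(m+2)}$ we obtain
\[
\square g\le(g-2b)|A|^2+\kappa/2\qquad\text{on }\{P>0\}.
\]
We may assume that $3\kappa\le b$. Proposition \ref{prop:flow}(b) for $v$ now gives
\[
\square P\le(g-Kv-2b)|A|^2\le(P-b)|A|^2\qquad\text{on }\{P>0\}.
\]

Let $\tilde\phi=\exp(t)(\phi+b/2)$, so that $\square\tilde\phi\ge\exp(t)|A|^2\phi\ge0$. Where $0<P\le b$ we have $\square P\le0$. Where $P\ge b$, \eqref{eq:philower} applies, and so
\[
\square P\le(1-b)|A|^2P,\qquad \square\tilde\phi\ge(1-b/2)|A|^2\tilde\phi.
\]
Take $p=2/b$. The function $\Phi=P^p\tilde\phi^{1-p}$ is convex in the pair $(P,\tilde\phi)$, so $\square\Phi\le0$ in both cases. Since $\Phi\le Cg^2$, \eqref{eq:mv} gives $\Phi(X,0)\le C\eta$. But $\Phi(X,0)\ge\kappa^p3^{1-p}$, which is impossible for small $\eta$.
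\end{proof}

\begin{lemma}\label{lem:sheets}
On some time interval of length one there is an open and closed part $\Sigma_t$ of the flow $\Gamma_t\cap B_{1/10}(\hat x)$ with $|A|\le C$, such that every point of $\hat M\cap B_{1/100}(\hat x)$ is within $2\rho/\bar s$ of each $\Sigma_t$.
\end{lemma}

\begin{proof}
Shift time so that $[0,100K]$ lies in the second half of $I$. Take normal coordinates $(y,h)\in\RR^m\times\RR$ at $\hat x$ with $e$ parallel to $\partial_h$, and work in the cylinder $|y|,|h|<\frac14$. Let $T$ be the arrival time of the flow, truncated to $[0,100K]$. Where $0<T<100K$ it is smooth and $DT=\nu/v$. Lemma \ref{lem:tilt} gives
\[
|D_yT|\le6\kappa|\partial_hT|+3K.
\]
By a partition of unity there is a smooth $\RR^m$-valued function $\omega$ with $|\omega|\le6\kappa$, such that $|D_yT+\omega\,\partial_hT|\le4K$ on $\{K\le T\le99K\}$. We lift segments in the $y$-plane by solving $dh=\omega\cdot dy$. A lift has slope at most $6\kappa$. If it starts where $4K\le T\le96K$, then $T$ changes by at most $2K$ along it.

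Let $X\in\hat M\cap B_{1/100}$, so that $T(X)=0$. By Proposition \ref{prop:flow}(a), a point within $\rho/\bar s$ of $X$ has $T=100K$. Move it along a lift to the vertical line through $X$. We get a point within $2\rho/\bar s$ of $X$ at which $T\ge98K$; say it lies above $X$. Between the two there are heights $h_0<h_1<h_2$ at which $T$ equals $10K$, $20K$ and $90K$, with
\[
10K\le T\le90K\ \text{on }[h_0,h_2],\qquad T\le20K\ \text{on }[h_0,h_1].
\]
Lifting the radial segments from these three points gives graphs $f_0<f_1<f_2$ over $\{|y-y(X)|<\frac15\}$. Let $R$ be the region between $f_0$ and $f_2$. Then $8K\le T\le92K$ on $R$. Moreover $T\le22K$ between $f_0$ and $f_1$, and $T\ge88K$ on the graph of $f_2$. Hence, for $30K\le t\le80K$, the set $\Gamma_t\cap R$ is an open and closed part of the flow over this disc. It passes within $2\rho/\bar s$ of $X$.

We now bound its area. A lift that starts on the graph of $f_1$ has $T\ge16K$, so it cannot meet the graph of $f_0$, where $T\le12K$. Therefore the $6\kappa$-Lipschitz function
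\[
f(y)=\inf_{y'}\big(f_1(y')+6\kappa|y-y'|\big)
\]
satisfies $f_0\le f\le f_1$. Let $\zeta\ge0$ be supported over the disc. Apply the divergence theorem to $\zeta\nu$ on $\{f<h<f_2,\ T<t\}$, using $\Div\nu\le\ff$. This gives
\[
\int_{\Gamma_t\cap R}\zeta\le\int_{\operatorname{graph}f}\zeta+\int_R(|D\zeta|+\ff\zeta).
\]
The region $R$ is swept out by the flow, so its volume is $o(1)$ by \eqref{eq:quiet}. Take $\zeta$ to be a cut-off backward heat kernel at a small fixed scale. We see that the Gaussian density ratios of $\Gamma_t\cap R$ are at most $1+C\kappa+o(1)$. For small $\kappa$, White's theorem gives $|A|\le C$ on $\Gamma_t\cap R\cap B_{1/10}$ for $40K\le t\le80K$. Let $\Sigma_t$ be the union of these sets over all $X$.
\end{proof}

We return to the original scale and deduce a statement about $V$ alone. Let $\cB(s)$ be the set of points of $M$ that are not the centre of any $(k_0,\eta_1)$-symmetric ball with radius in $[L^5s,r_*]$.

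\begin{prop}\label{prop:structure}
Let $\rho^{1/100}\le s\le\rho^{1/(100n)}$ and $x\in M\setminus\cB(s)$. Then $V\llcorner B_{10s}(x)$ is a sum of boundedly many stationary integral varifolds $V_i$ with disjoint supports. There are positive integers $q_i$, and disjoint graphs $S_i$ with gradient $o(1)$ over a common hyperplane in normal coordinates at $x$, such that:
\begin{enumerate}
\item[(a)] on $S_i$ we have $s^{k+1}|\nabla^kA|\le C_k$ for all $k$, and $s^k|\nabla^kH|\le\rho^{4/5}$ for $k\le2$;
\item[(b)] $\spt V_i$ lies within $C\rho$ of $S_i$, and $S_i\cap B_{9s}(x)$ lies within $C\rho$ of $\spt V_i$;
\item[(c)] for any ball $B\subset B_{9s}(x)$ of radius $\ell\ge\rho^{2/5}$, we have $\|V_i\|(B)=q_i\cH^n(S_i\cap B)+o(\ell^n)$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:sheets}, noting that $s/\bar s\le L^{-2}$. On a time interval of length $s^2$, the sheets of $\Sigma_t$ that come within $1000s$ of $\hat x$ are disjoint graphs with gradient $o(1)$ over a common hyperplane. By the area bound there are at most $Q$ of them, for a constant $Q$. The segment $\{x\}\times[-s,s]$ lies within $2\rho$ of their union, so we may take the hyperplane to contain $\partial_z$. Write the sheets as $f_1<\dots<f_l$, with $f_i=f_i(y,z,t)$ for $y\in\RR^n$ and $|y|,|z|<100s$. By interior estimates, all their derivatives are bounded at scale $s$.

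Each gap $G=f_{i+1}-f_i$ is a positive solution of a linear uniformly parabolic equation on a larger cylinder, up to a term $O(\ff)$ that is negligible below. Choose $Q$ separated time intervals $J_1<\dots<J_Q$ of length comparable to $s^2$. The Harnack inequality gives
\[
\sup_{J_a}G\le C_0\inf_{J_{a'}}G+\rho\qquad\text{for }a<a'.
\]
Let $\alpha_a=10\rho(2C_0)^{Q-a}$. If $G$ takes the value $\alpha_a$ during $J_a$, then $G>\alpha_{a'}$ throughout $J_{a'}$ for every $a'>a$. There are fewer than $Q$ gaps, so for some $a$ no gap takes the value $\alpha_a$ during $J_a$.

On $J_a$, group together consecutive sheets whose gap is less than $\alpha_a$. Each nearby point of $\hat M$ is within $3\rho$ of exactly one group. So the groups divide $\hat M$ into open and closed parts, which are therefore independent of $z$ and $t$. The parts that meet $B_{10s}(\hat x)$ define the varifolds $V_i$.

Fix one such part, and a sheet $f$ in its group. Every point of the graph of $f$ over $|y|,|z|\le20s$ is within $C\rho$ of this part. Otherwise we rescale by the distance to the part and let $j\to\infty$. The limit is a nonzero stationary varifold that lies in a hyperplane and omits an open subset of it, contrary to the constancy theorem. The constancy theorem gives (c) in the same way.

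It follows that $|f(y,z,t)-f(y,0,t_0)|\le C\rho$, where $t_0$ is the midpoint of $J_a$. By interpolation, the $C^4$ norm of this difference at scale $s$ is at most $C(\rho/s)^{9/10}$. Let $S_i$ be the graph of $f(\cdot,0,t_0)$. The equation for $f$ gives
\[
s^k|\nabla^kH|\le C\rho^{9/10}s^{-19/10}+C\ff\le\rho^{4/5}\qquad(k\le2).\qedhere
\]
\end{proof}

\section{Regularity}\label{sec:reg}

Put
\[
s=\rho^{1/100},\qquad s_1=s^{1/n},\qquad \sigma=\rho^{2/5}.
\]
If $n\le6$, then $\cB(s)$ and $\cB(s_1)$ are empty for large $j$. If $n\ge7$, Theorem \ref{thm:NV} shows that
\begin{equation}\label{eq:cover}
\cB(s)\text{ is covered by }r_*^{-8}s^{7-n}\text{ balls of radius }s,
\end{equation}
and likewise with $s_1$ in place of $s$. Let $\mathcal E$ be the set of points that lie in $\cB(s_1)$ for all large slow $j$. Since $r_*^{-8}=s_1^{-o(1)}$, we have $\dim\mathcal E\le n-7$.

\begin{prop}\label{prop:reg}
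Every point $p\in M\setminus\mathcal E$ is regular.
\end{prop}

\begin{proof}
Pass to a sequence of slow indices for which $p\notin\cB(s_1)$. Let $q=\Theta(p)$, and fix $r_0>0$ such that
\begin{equation}\label{eq:ratio}
\Theta(x,r)\le q+2^{-n-1}\qquad\text{for }x\in B_{2r_0}(p),\ r\le r_0.
\end{equation}
Apply Proposition \ref{prop:structure} at $p$ at the scale $s_1$. By monotonicity, the piece $V_i$ through $p$ has $q_i=q$. In particular $q$ is an integer. By \eqref{eq:ratio}, no other piece meets $B_{2s_1}(p)$.

For $x\in M\cap B_{2r_0}(p)$ we define the \emph{thickness} $\thk(x)$. If $\Theta(x,\sigma)\ge q-\frac12$, it is the least width of a slab in $T_xN$ containing $\exp_x^{-1}(M\cap B_\sigma(x))$. Otherwise it is $+\infty$.

Fix a smooth concave nondecreasing function $\beta$ with $\beta(a)=a$ for $a\le\frac12$ and $\beta(a)=1$ for $a\ge2$. Put $L'=\frac1{10}|\log\rho|$ and
\[
\Xi(a)=-\frac1{L'}\log\beta\big(\rho^{-1/2}(a+\rho^{3/5})\big),\qquad \chi=\Xi(\thk).
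\]
Then $0\le\chi\le1$, and $\chi=0$ where $\thk\ge2\rho^{1/2}$. On $M\cap B_{s_1}(p)$ we have $\thk\le\rho^{7/10}$, so
\begin{equation}\label{eq:start}
\chi=1-o(1)\quad\text{on }M\cap B_{s_1}(p).
\end{equation}

\begin{claim}\label{claim}
There is a function $\mathcal G\ge0$ on $M$ such that
\begin{align}
\int\chi\,\Delta_V\xi\,d\mu&\ge L'\int\xi\,\mathcal G\,d\mu-C\int\xi\,d\mu-Cs^4\|\xi\|_{C^2},\label{eq:sub}\\
\Big|\int\chi\Div_VY\,d\mu\Big|&\le\int|Y|\sqrt{\mathcal G}\,d\mu+Cs^4\|Y\|_{C^1},\label{eq:fv}
\end{align}
for all functions $\xi\ge0$ and vector fields $Y$ supported in $B_{r_0}(p)$.
\end{claim}

\begin{proof}[Proof of the claim]
Cover $M\cap B_{r_0}(p)$ by at most $Cs^{-n}$ balls $B_s(x_a)$ with $x_a\in M$ and bounded overlap. Choose a partition of unity $\zeta_a$ with $|D^k\zeta_a|\le Cs^{-k}$. We estimate the terms given by $\zeta_a\xi$ and $\zeta_aY$ separately. By \eqref{eq:cover}, those with $x_a\in\cB(s)$ contribute at most $Cr_*^{-8}s^{7-n}s^{n-2}\le s^4$ times the norm of $\xi$ or $Y$. We discard them, and also the balls on which $\chi$ vanishes.

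In each remaining ball we apply Proposition \ref{prop:structure}, and we pick a point $x$ with $\thk(x)\le2\rho^{1/2}$. The pieces that meet $B_\sigma(x)$ have total multiplicity at least $q$. By (a) and the elliptic Harnack inequality, their graphs lie within $C\rho^{1/2}$ of each other in $B_{9s}(x_a)$. By \eqref{eq:ratio}, their total multiplicity is exactly $q$, and no other piece meets $B_{3s}(x)$.

Let $S$ be the lowest of these graphs. Write the highest as the normal graph of a function $G\ge0$ over $S$; it may be that $G=0$. The quadratic terms in the mean curvature operator are $O(\rho s^{-3})$, so
\[
\Delta_SG+(|A|^2+\Ric(\nu,\nu))G=O(\rho^{4/5}).
\]
Put $h=G+\rho^{3/5}$. Then $\Delta_Sh\le Ch$, and the Harnack and Schauder estimates give $s^k|\nabla^kh|\le Ch$ for $k\le3$. Let $\pi$ be the projection to $S$, and put $\chi_a=\Xi(G\circ\pi)$. Since $\beta$ is concave,
\[
\Delta_S\chi_a\ge L'|\nabla^S\chi_a|^2-C,\qquad |D^k\chi_a|\le Cs^{-k}\quad(k\le3).
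\]
On $M\cap B_s(x_a)$, Proposition \ref{prop:structure} gives $\thk=G\circ\pi+O(\rho^{7/10})$, because $\sigma^2/s\le\rho^{7/10}$. Hence
\begin{equation}\label{eq:chia}
|\chi-\chi_a|\le C\rho^{1/10}=Cs^{10}.
\end{equation}

Let $\alpha(x)$ be the angle between $T_xV$ and $T_{\pi(x)}S$. Test the stationarity of the selected pieces with a cutoff of $D\dist(\cdot,S)^2$. This gives $\int_{B_s(x_a)}\alpha^2\,d\mu\le C\rho^{1/2}s^{n-1}$. Consequently, on $M\cap B_s(x_a)$,
\[
\Delta_V\chi_a\ge L'|\nabla\chi_a|^2-C-CL's^{-2}(\alpha+\rho^{1/2}/s),
\]
and the last term has integral at most $s^{n+8}$. Now replace $\chi$ by $\chi_a$ using \eqref{eq:chia}, integrate by parts, and sum over $a$. The claim follows, with $\mathcal G=\sum_a\zeta_a|\nabla\chi_a|^2$.
\end{proof}

After passing to a subsequence, $\chi$ converges weakly-$*$ in $L^\infty(\mu)$ to a function $\chi_\infty$ with values in $[0,1]$. Consider the varifold $V'=(1-\chi_\infty)V$. We prove three things about it.

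First, $V'$ is stationary in $B_{r_0}(p)$. Indeed, by \eqref{eq:sub} we have $\int\mathcal G\,d\mu=O(1/L')$ on compact subsets, and we apply \eqref{eq:fv}.

Second, $V'=V$ on the open set $\{\Theta<q\}\cap B_{r_0}(p)$. To see this, suppose that $\chi(x_j)>0$ and $x_j\to x$. Then $M\cap B_\sigma(x_j)$ lies in a slab of width $o(\sigma)$, and $\Theta(x_j,\sigma)\ge q-\frac12$. By integrality, $\Theta(x_j,\sigma)\ge q-o(1)$. By monotonicity, $\Theta(x)\ge q$.

Third, $V'$ has density zero at $p$. Let $\varphi$ be a smooth nonincreasing function that equals $1$ near $0$ and vanishes on $[1,\infty)$. Put $\mathsf r=\dist(\cdot,p)$ and
\[
\mathcal I(\ell)=\ell^{-n}\int\chi\,\varphi(\mathsf r/\ell)\,d\mu,\qquad \xi_\ell=\int_{\mathsf r}^\infty a\,\varphi(a/\ell)\,da.
\]
Then $\|\xi_\ell\|_{C^2}\le C$ and $\Delta_V\xi_\ell\le-n\varphi-(\mathsf r/\ell)\varphi'+C\ell^2\varphi$. So \eqref{eq:sub} gives
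\[
\mathcal I'(\ell)\ge-C\ell-Cs^4\ell^{-n-1}.
\]
Integrate from $s_1$ to $\ell$, using \eqref{eq:start} and $s^4s_1^{-n}=s^3$. In the limit,
\[
\ell^{-n}\int\chi_\infty\,\varphi(\mathsf r/\ell)\,d\mu\ge q\int_{\RR^n}\varphi(|y|)\,dy-C\ell^2.
\]
Since $\Theta(p)=q$, the density of $V'$ at $p$ is zero.

The density of the stationary varifold $V'$ is upper semicontinuous, and it is at least one on $M\cap\{\Theta<q\}$. So $p$ is not in the closure of that set. Thus $q^{-1}V$ has density at least one on $M$ near $p$, and density one at $p$. By Allard's theorem, $p$ is regular.
\end{proof}

\section{Fattening}\label{sec:proofs}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If finitely many indices are slow, Lemma \ref{lem:osgood} gives (ii). Otherwise $\sing M\subset\mathcal E$ by Proposition \ref{prop:reg}, which gives (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}]
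The level set flow of a smooth closed hypersurface agrees with its smooth flow, which here is static. For a singular point, apply Theorem \ref{thm:main} to the component of $M$ that contains it.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:leaves}]
By avoidance, $F_1(M)$ is disjoint from every $M_i$. So (ii) fails.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:brakke}]
Let $V$ be the reduced boundary of $\Omega$. The set $M$ is rectifiable and satisfies a lower mass bound, so its Minkowski content is $\cH^n(M)=\mu(N)$ \cite[Theorem 2.104]{AFP}. By the coarea formula there are $a_i\to0$ for which the perimeters of
\[
\Omega_i=\Omega\cup\{\dist(\cdot,M)<a_i\}\qquad\text{and}\qquad\Omega\setminus\{\dist(\cdot,M)<a_i\}
\]
add up to at most $2\mu(N)+o(1)$. By lower semicontinuity, the perimeter measures of $\Omega_i$ converge to $\mu$.

Start a Brakke flow from each $\partial\Omega_i$ by elliptic regularization, and pass to a limit \cite{Ilm94}. We obtain an integral Brakke flow $\mu_t$ with $\mu_t(N)\le\mu(N)$. It dominates the perimeter measures of sets that converge to $\Omega$ in $L^1$ as $t\searrow0$. Hence $\mu_t\rightharpoonup\mu$. Each approximating flow avoids $F_t(M)$, so (ii) gives $\spt\mu_t\cap M=\emptyset$.
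\end{proof}

\subsection{Sharpness}\label{sec:sharp}
Fix $o\in\mathbb S^4$, and let
\[
N=\mathbb S^4\times\mathbb S^4,\qquad M=\{(x,y):\dist(x,o)=\dist(y,o)\}.
\]
Then $M$ is minimal by symmetry. It has two singular points, each modelled on the Simons cone. We claim that $F_t(M)=M$.

Choose a smooth $O(4)\times O(4)$-invariant function $\psi$ that is odd under exchange of the factors, has zero set $M$, and has $D\psi\ne0$ on the regular part of $M$. We take $\psi=\pm(|x|^4-|y|^4)$ in normal coordinates near the singular points. In the Euclidean metric, $\tr_{(D\psi)^\perp}D^2\psi$ has the same sign as $\psi$ \cite{DPP}. The error caused by the metric is odd and of order four at the singular points, so it is $O(|\psi|)$. Away from these points, $\tr_{(D\psi)^\perp}D^2\psi$ is smooth near $M$ and vanishes on $M$. Hence
\[
\tr_{(D\psi)^\perp}D^2\psi\ge-C\psi\qquad\text{on }\{0<\psi<c\}.
\]
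By \eqref{eq:barrier}, $F_t(M)$ cannot reach $\{|\psi|=\delta e^{2Ct}\}$ while $\delta e^{2Ct}<c$. Letting $\delta\to0$ proves the claim. The product with a flat torus of dimension $n-7$ gives an example for each $n\ge7$.

\appendix

\section{Distance functions and junctions}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:dist}]
Let a smooth function $\varphi$ touch $d$ from below at $(x,t_0)$, where $0<d<d_0$. Let $y\in Z_{t_0}$ be a nearest point, and identify $T_yN$ with $T_xN$ by parallel transport. Then $\xi=D\varphi$ is the unit tangent of the geodesic from $y$ to $x$, and $D^2\varphi(\xi,\xi)\le0$.

Given a hyperplane $S$, let $R$ be the rotation through an angle $\alpha\in[0,\frac\pi2]$ that takes $\xi^\perp$ to $S$. For $b\in[\frac12,1]$, let $T$ be the linear map with $T=b^{-1}R$ on $\xi^\perp$ and $T\xi=0$. The function
\[
\psi(\exp_yv,t)=\varphi(\exp_xTv,t)-\dist(\exp_xTv,\exp_yv)
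\]
is nonpositive on $Z_t$ for $t\le t_0$. At $(y,t_0)$ it vanishes and has gradient $\xi$. By the second variation of length,
\[
D^2\psi(v,v)=D^2\varphi(Tv,Tv)-d^{-1}|(Tv-v)^{\perp}|^2+O(d)|v|^2,
\]
where $\perp$ denotes the component orthogonal to $\xi$. So \eqref{eq:barrier} gives
\begin{equation}\label{eq:app}
\tr_SD^2\varphi\le b^2\partial_t\varphi+\frac{(n-1)(1-b)^2+(b-\cos\alpha)^2}{d}+Cd.
\end{equation}

Choose $b=(n-1+\cos\alpha)/n$. The numerator in \eqref{eq:app} is then $(1-\frac1n)(1-\cos\alpha)^2$, which is at most $(1-\frac1n)\sin^2\alpha$. This proves (a), because
\[
\tr_SD^2\varphi^{1/n}=\tfrac1n\varphi^{1/n-1}\big(\tr_SD^2\varphi-(1-\tfrac1n)\varphi^{-1}\sin^2\alpha\big).
\]

For (b), suppose first that $\Psi'(d)>0$. A test function then has the form $\Psi(\varphi)$, and
\[
\cQ(\Psi(\varphi))=\Psi'\tr_{\xi^\perp}D^2\varphi+\frac{\Psi''+\Psi'D^2\varphi(\xi,\xi)}{1+\Psi'^2}.
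\]
Now use \eqref{eq:app} with $S=\xi^\perp$ and $b=1$. If $\Psi'(d)=0$, then also $\Psi''(d)=0$. Comparison with small spheres gives $d(x,t)\le d(x,t_0)+C\sqrt{t_0-t}$. So a test function has zero gradient, nonpositive Hessian and nonnegative time derivative.
\end{proof}

The next lemma is a form of the slicing argument used in \cite{SS,Ilm96,TW}.

\begin{lemma}\label{lem:junction}
Let $\Sigma_i$ be smooth properly embedded hypersurfaces in $B_1^2\times B_1^{m-1}$ with $\int_{\Sigma_i}(1+|A|^2)\le C$. Suppose that they converge as varifolds to $\mathbf C_0\times B_1^{m-1}$, where $\mathbf C_0$ is a finite union of rays from the origin, with multiplicities. Then $\mathbf C_0$ is contained in a line.
\end{lemma}

\begin{proof}
Use coordinates $(x,y)\in\RR^2\times\RR^{m-1}$. Write $\nu=(\nu^x,\nu^y)$, and let $\gamma_y$ be the slice of $\Sigma_i$ at $y$. If the conclusion fails, there are nonnegative $\psi_1,\psi_2\in C_c^\infty(B^2_{1/2})$, each with positive integral over $\mathbf C_0$, such that no line through the origin meets both supports. Let $b(\nu)$ be a smooth even cutoff that equals $1$ where $|\nu^x|=1$ and vanishes where $|\nu^x|\le\frac12$. Put $G_a(y)=\int_{\gamma_y}\psi_a\,b(\nu)$.

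Differentiating along the tangent fields $\partial_{y_k}-\nu^{y_k}\nu^x/|\nu^x|^2$ shows that $\int|DG_a|\le C\int_{\Sigma_i}(1+|A|)\le C$. The weak limit of $G_a$ is a positive constant, so $G_a$ converges to that constant in $L^1$. By the coarea formula and Sard's theorem, we can choose smooth slices $\gamma=\gamma_{y_i}$ with
\[
G_1(y_i),G_2(y_i)\ge c,\qquad \int_\gamma(1+|A|^2)\le C,\qquad \int_\gamma\big(|\nu^y|^2+(x\cdot\nu^x)^2\big)\to0.
\]

The normal $\nu$ is uniformly $C^{1/2}$ along $\gamma$. So every component that contributes to $G_1$ or $G_2$ has length bounded below; on a closed component this holds because $\nu^x$ must turn. On these components $\nu^y$ and $x\cdot\nu^x$ tend to zero uniformly. Hence they subconverge in $C^1$ to diameters of $B_1^2$. One limit meets $\spt\psi_1$ and another meets $\spt\psi_2$, so the two cross transversally. This contradicts the embeddedness of $\gamma$.
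\end{proof}

\end{document}
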